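\documentclass[a4paper,twoside]{amsart}

\title[A Positivstellensatz with polynomial degree bounds]
{A Positivstellensatz with polynomial degree bounds for projective real varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{lab}[prop]{}

\renewcommand{\subset}{\subseteq}
\renewcommand{\P}{{\mathbb{P}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\scrO}{{\mathscr O}}
\newcommand{\scrH}{{\mathscr H}}
\newcommand{\scrI}{{\mathscr I}}
\renewcommand{\emptyset}{\varnothing}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theta}{\vartheta}
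\newcommand{\ol}{\overline}
\newcommand{\bil}[2]{\langle{#1},{#2}\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We show that an approximate sum of squares identity on a projective
$\R$-variety of dimension $n$ can be made exact, at the cost of a
factor $O(n)$ in the degree. Namely, if
$|f-\sum q_i^2|\le\theta\sum|q_i|^2$ at all complex points, with
$\theta<1$, then $f$ is a quotient of sums of squares whose degree is
about $n/(1-\theta)$ times that of $f$. The $q_i$ may have arbitrary
common zeros, and the order in $n$ is optimal. Approximate identities
are then constructed from Bergman kernels. The result is a
Positivstellensatz for nonsingular $X\subset\P^m$ whose degree bound
is polynomial in the dimension, in a bound for the canonical class, in
the curvature of $X(\CC)$ near $\P^m(\R)$, and in the degree and the
reciprocal minimum of $f$. It involves no {\L}ojasiewicz constant. We
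also show that a feasible moment relaxation of order $N\ge2(n+3)d+2$
for equations of degree $d$ in $\P^n$ forces an exact complex solution
within distance $O(\sqrt{n/N})$ of $\P^n(\R)$. The main tool is
Skoda's division theorem, used as a maximum principle for positive
linear functionals.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f\in\R[x_0,\dots,x_n]$ be a form of degree $d$ with
$\epsilon\le f\le1$ on the unit sphere. Reznick \cite{Re} proved that
$f\cdot(x_0^2+\cdots+x_n^2)^N$ is a sum of squares for some $N$ of
order $nd^2/\epsilon$. Scheiderer \cite{Sch} extended the qualitative
part of this theorem to positive sections of invertible sheaves on
projective $\R$-varieties. His proof gives no bound for the exponent.

Reznick's bound is polynomial in all parameters, and it is natural to
ask how much of this survives on other varieties, or when $f$ has
zeros. For curves there are sharp bounds by Blekherman, Smith and
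Velasco \cite{BSV}. In arbitrary dimension, Lombardi, Perrucci and Roy
\cite{LPR} gave a bound that is independent of the coefficients and is
a tower of five exponentials. There is also a large literature on the
dependence on $\epsilon$, see \cite{FF}, \cite{BM} and the recent
papers \cite{Bl}, \cite{ZG}. Apart from special sets like spheres or
cubes, the constants in the bounds of this type that are known to us
depend on the defining polynomials, typically through a
{\L}ojasiewicz inequality. Such constants are unbounded in families.

The idea of this paper is easy to describe. An obstruction to a sum of
squares identity is a linear functional $\lambda$ that is nonnegative
on squares. Given sections $q_i$ and $g=\sum q_i^2$, we compare the
quadratic form $\lambda(\eta^2)$ with an $L^2$ norm of $\eta$ over the
\emph{complex} points, weighted by a power of $\sum|q_i|^2$. By
Skoda's division theorem, the largest ratio between the two grows at
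most by the factor $k/(k-n)$ when one passes from the $k$-th power to
the next. This factor does not see the singularities of the $q_i$. On
the other hand, multiplication by $g$ does not change the value of
$\lambda$. So a section that attains the largest ratio has to
concentrate where $|g|$ is close to $\sum|q_i|^2$, which means that
the vector $(q_i)$ is nearly real there.

There are two main results. The first is proved in
Sect.~\ref{secexact} and converts approximate identities into exact
ones (Theorem \ref{exact}). For forms in $n+1$ variables it reads as
follows. If
\begin{equation}\label{eqintro}
\Bigl|f(z)-\sum_iq_i(z)^2\Bigr|\>\le\>\theta\sum_i|q_i(z)|^2
\qquad(z\in\CC^{n+1})
\end{equation}
with real forms $q_i$ and $\theta<1$, then $sf=t$ with sums of squares
$s\ne0$ and $t$, where $\deg(t)\le(\frac n{1-\theta}+3)\deg(f)$.
Nothing is assumed about the number of the $q_i$ or their common
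zeros, so this is a Nichtnegativstellensatz in every dimension. It
contains a bound of Reznick's order as a special case (Remark
\ref{reznick}), and its order in $n$ is optimal (Proposition
\ref{lower}). We prove it on any nonsingular projective variety and
with semi-algebraic constraints. A variant provides an explicit
denominator that does not depend on $f$ (Theorem \ref{uniform}).

The second main result is a Positivstellensatz in which positivity is
assumed at the real points only (Theorem \ref{main}). Let
$X\subset\P^m$ be nonsingular of dimension $n$, and suppose that
$\omega_X^{-1}(a)$ has a nonzero section. Let $\kappa\ge1$ bound the
second fundamental form of $X(\CC)$ near $\P^m(\R)$. If a form $f$ of
even degree $d$ satisfies $|f|\le1$ on the unit sphere and
$f\ge\epsilon$ on $X(\R)$, then $f$ is a quotient of sums of squares
on $X$ of degree
$$O\Bigl(\frac n\epsilon\,\bigl(a+n^2R^2\log R\bigr)\Bigr),\qquad
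R=\kappa+\frac{d^2}\epsilon,$$
with an absolute implied constant. Different sheets of $X$, real or
not, are allowed to come arbitrarily close to each other and to
$\P^m(\R)$. The approximate identity needed here comes from a
pointwise estimate for Bergman kernels, proved in Sect.~\ref{secsep}.
In Sect.~\ref{secsys} we apply the method to arbitrary systems of
homogeneous equations.

We do not prove a bound polynomial in $n$ and $d$ for \emph{all}
nonnegative forms, and we do not know whether such a bound holds. Our
results show that this question has equivalent forms in which no exact
identity occurs. It suffices to solve Hilbert's 17th problem with
relative error $\frac12$ (Corollary \ref{h17}). For a variety without
real points, it suffices to find a map of small degree to projective
space under which no path between conjugate points has a small image
(Corollary \ref{paths}).

Skoda's theorem was applied to the effective Nullstellensatz by
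Brownawell \cite{Br} and by Ein and Lazarsfeld \cite{EL}. For sums of
\emph{hermitian} squares, Bergman kernels were used by Catlin and
D'Angelo \cite{CD}, and by Varolin \cite{Va} in the presence of base
points. The cutoff argument in Sect.~\ref{secsep} goes back to
H\"ormander \cite{Ho}. A lower bound linear in $n$ for Hilbert's 17th
problem is due to Blekherman, Gouveia and Pfeiffer \cite{BGP}. Our
lower bound, which has to respect \eqref{eqintro}, rests on a
functional constructed by Grigoriev \cite{Gr}.

\section{Notations and preliminaries}\label{secprelims}

\begin{lab}
Varieties, invertible sheaves and sections are defined over $\R$,
unless we speak of complex sections. Tensor products of invertible
sheaves are written as products. The canonical sheaf of a nonsingular
variety $X$ is $\omega_X$, and complex conjugation on $X(\CC)$ is
$z\mapsto\ol z$. Throughout, the dimension $n$ is at least one. If $X$
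is integral and nonsingular and has a real point, then $X(\R)$ is
Zariski dense in $X$ (\cite{Sch} Sect.~1). The letter $C$ denotes
absolute constants.

On projective space we write $w=\sum_ix_i^2$. The angle $\delta(z,z')$
between two points of $\P^m(\CC)$ is given by
$\cos\delta=|\bil z{z'}|/|z||z'|$. This is the Fubini--Study distance
with sectional curvatures in $[1,4]$. We also use the metric
$\dist=\sin\delta$, which satisfies $\dist\le\delta\le2\dist$.
\end{lab}

\begin{lab}\label{norms}
Let $Y$ be a nonsingular projective $\R$-scheme of pure dimension $n$.
Let $E$ be an invertible sheaf with a smooth, conjugation invariant
hermitian metric of semipositive curvature. Let $q_1,\dots,q_m$ be
sections of an invertible sheaf $L$ that do not all vanish identically
on any component of $Y$, and put
$$g=\sum_iq_i^2,\qquad G=\sum_i|q_i|^2.$$
An inequality like $|f|\le G$, for a section $f$ of $L^2$, does not
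depend on the choice of local trivializations. For a complex section
$\eta$ of $\omega_YEL^k$, the expression $|\eta|^2G^{-k}$ is a measure
on $Y(\CC)$, and we put
$$\|\eta\|_k^2\>=\>\int_{Y(\CC)}|\eta|^2G^{-k}.$$
Let $\scrH_k$ be the euclidean vector space of real sections of
$\omega_YEL^k$ with finite norm. Its complexification is the hermitian
space of all complex sections with finite norm.
\end{lab}

We need three results from complex geometry. The first is Skoda's
division theorem. See \cite{Sk1}, and \cite{Sk2}, \cite{De1} for the
version on manifolds.

\begin{thm}\label{skoda}
In the situation of \ref{norms} let $k>n$. Any complex section $\eta$
of $\omega_YEL^{k+1}$ with finite norm can be written
$\eta=\sum_iq_i\eta_i$, with complex sections $\eta_i$ of
$\omega_YEL^k$ that satisfy
$$\sum_i\|\eta_i\|_k^2\>\le\>\frac k{k-n}\,\|\eta\|_{k+1}^2.$$
\end{thm}

If $\eta$ is real we can replace the $\eta_i$ by their real parts. The
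second result is the H\"ormander--Demailly estimate, and the third is
Nadel's vanishing theorem. For both see \cite{De2} Ch.~5.

\begin{thm}\label{hoer}
Let $Y$ be a complex projective manifold of dimension $n$, with a
K\"ahler form $\Theta$. Let $F$ be a line bundle with a singular
hermitian metric $h$ whose curvature current is at least $\Theta$.
\begin{itemize}
\item[(a)]
If $\alpha$ is a $\ol\partial$-closed $F$-valued $(n,1)$-form with
$\int|\alpha|^2_{\Theta,h}\,dV_\Theta<\infty$, there is an
$(n,0)$-form $v$ with $\ol\partial v=\alpha$ and
$\int|v|_h^2\le\int|\alpha|^2_{\Theta,h}\,dV_\Theta$.
\item[(b)]
$H^i(Y,\omega_YF\otimes\scrI(h))=0$ for $i\ge1$, where $\scrI(h)$ is
the multiplier ideal of $h$.
\end{itemize}
\end{thm}

\begin{lab}\label{nonzero}
Let $H$ be very ample on $Y$, and let $F$ have a singular metric $h$
of semipositive curvature. By \ref{hoer}(b) the sheaf
$\omega_YH^{n+1}F\otimes\scrI(h)$ is $0$-regular with respect to $H$.
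By Mumford's lemma it is generated by its global sections. We always
give $H$ the Fubini--Study metric defined by a real basis of sections.
In particular, $\scrH_k\ne0$ for all $k\ge0$ when $E=H^{n+1}$.
\end{lab}

\section{Positive functionals and $L^2$ norms}\label{secfunc}

In this section we keep the setting of \ref{norms}. We fix an integer
$l>n$ and a linear functional $\lambda$ on $H^0(Y,(\omega_YEL^l)^2)$
that is nonnegative on the squares of all sections of $\omega_YEL^l$.
For $k\le l$ put
$$\mu_k\>=\>\max\bigl\{\lambda(\eta^2g^{l-k})\colon\eta\in\scrH_k,\
\|\eta\|_k\le1\bigr\}.$$
All results of this paper depend on the following lemma.

\begin{lem}\label{growth}
For $n<k<l$ we have $\mu_{k+1}\le\frac k{k-n}\,\mu_k$.
\end{lem}

\begin{proof}
Let $\eta\in\scrH_{k+1}$, and write $\eta=\sum_iq_i\eta_i$ with
$\eta_i\in\scrH_k$ as in Theorem \ref{skoda}. Lagrange's identity
$$g\sum_i\eta_i^2-\eta^2\>=\>\sum_{i<j}(q_i\eta_j-q_j\eta_i)^2$$
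can be multiplied by the sum of squares $g^{l-k-1}$. Applying
$\lambda$ we get
\[
\lambda(\eta^2g^{l-k-1})\>\le\>\sum_i\lambda(\eta_i^2g^{l-k})\>\le\>
\mu_k\sum_i\|\eta_i\|_k^2\>\le\>\frac k{k-n}\,\mu_k\,
\|\eta\|_{k+1}^2.\qedhere
\]
\end{proof}

\begin{prop}\label{extremal}
Let $k>n$ and $l=k+2$, and assume $\scrH_k\ne0$. Choose
$\eta\in\scrH_k$ with $\|\eta\|_k=1$ and $\lambda(\eta^2g^2)=\mu_k$.
Then for any section $p$ of $L^2$ with $p\eta\in\scrH_{k+2}$ we have
$$|\lambda(\eta^2gp)|\>\le\>\frac k{k-n}\,\|p\eta\|_{k+2}\cdot\mu_k.$$
\end{prop}

\begin{proof}
The Cauchy--Schwarz inequality for $\lambda$ gives
$$\lambda(g\eta\cdot p\eta)^2\>\le\>\lambda(g^2\eta^2)\,
\lambda(p^2\eta^2)\>\le\>\mu_k\,\mu_{k+2}\,\|p\eta\|_{k+2}^2.$$
By Lemma \ref{growth}, $\mu_{k+2}\le(\frac k{k-n})^2\mu_k$.
\end{proof}

\section{From approximate to exact identities}\label{secexact}

In this section and the next, $X$ is an integral nonsingular
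projective $\R$-variety of dimension $n$, and $H$ is a very ample
invertible sheaf on $X$.

\begin{lab}\label{reps}
Let nonzero sections $h_j\in H^0(X,N_j^2)$ be given, $j=1,\dots,r$,
where $r=0$ is allowed. For $e\in\{0,1\}^r$ write
$h^e=\prod_jh_j^{e_j}$ and $N^e=\prod_jN_j^{e_j}$. For an invertible
sheaf $L$, let $T(L)$ be the set of sections of $L^2$ that have a
representation
\begin{equation}\label{eqrep}
g\>=\>\sum_ih^{e(i)}q_i^2,\qquad q_i\in H^0(X,LN^{-e(i)}),\quad
e(i)\in\{0,1\}^r.
\end{equation}
The representation is \emph{nontrivial} if some $q_i$ is nonzero. Its
\emph{majorant} is $G=\sum_i|h^{e(i)}|\,|q_i|^2$. If the set
$$K\>=\>\{\xi\in X(\R)\colon h_1(\xi)\ge0,\dots,h_r(\xi)\ge0\}$$
is Zariski dense in $X$, then a section with a nontrivial
representation is nonzero.
\end{lab}

\begin{thm}\label{exact}
Let $g\in T(L)$ have a nontrivial representation with majorant $G$.
Let $0\le\theta<1$, and let $f\in H^0(X,L^2)$ satisfy
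$$|f-g|\>\le\>\theta\,G\quad\text{on }X(\CC).$$
Let $k>n/(1-\theta)$ be an integer, and put
$c=1-\frac{\theta k}{k-n}>0$ and $P=\omega_XH^{n+1}N_1\cdots N_r$.
There are $s\in T(PL^k)$ and $t\in T(PL^{k+2})$, with representations
that are not both trivial, such that
\begin{equation}\label{eqexact}
s\,g\,(f-cg)\>=\>t.
\end{equation}
If $K$ is Zariski dense in $X$, then $sg$ is a nonzero element of
$T(PL^{k+1})$ with $sg\cdot f\in T(PL^{k+2})$.
\end{thm}

\begin{proof}
We first remove the constraints by passing to a covering. Let
$X_0\to X$ be the finite covering of degree $2^r$ obtained by
adjoining square roots $y_j$ of the $h_j$. It is \'etale over
$X^\circ=X\setminus\{h_1\cdots h_r=0\}$. Let $Y\to X_0$ be a
projective resolution of singularities that is an isomorphism over
$X^\circ$. We use the same names for objects on $X$ and for their
pullbacks to $Y$. The sections $y^{e(i)}q_i$ of $L$ on $Y$ have $g$ as
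their sum of squares, and $G$ as their sum of squared absolute values.
We apply \ref{norms} to these sections and to $E=H^{n+1}$.

The function $\log G$ is locally plurisubharmonic on $X(\CC)$. By
\ref{nonzero} there is a nonzero section $\eta$ of
$\omega_XH^{n+1}L^k$ with $\int|\eta|^2G^{-k}<\infty$. Pulling it back
we see that $\scrH_k\ne0$.

Fix a norm on $V=H^0(Y,\omega_YEL^{k+2})$. Consider the compact set
consisting of the sections $\zeta^2$, with $\zeta\in V$ of norm one,
and the sections $-\eta^2g(f-cg)$, with $\eta\in\scrH_k$ of norm one.
We claim that its convex hull contains $0$. Otherwise some linear
functional $\lambda$ is strictly positive on this set. Choose $\eta$
as in Proposition \ref{extremal} and put $p=g-f$. The hypothesis
implies $\|p\eta\|_{k+2}\le\theta$. Therefore
$$\lambda\bigl(\eta^2g(f-cg)\bigr)\>=\>(1-c)\mu_k-\lambda(\eta^2gp)
\>\ge\>\Bigl(1-c-\frac{\theta k}{k-n}\Bigr)\mu_k\>=\>0,$$
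which is a contradiction. So we have an identity
\begin{equation}\label{eqcover}
g\,(f-cg)\sum_i\eta_i^2\>=\>\sum_j\zeta_j^2
\end{equation}
on $Y$ in which the $\eta_i$ and $\zeta_j$ are not all zero.

It remains to descend to $X$. Let $Q$ be an invertible sheaf on $X$,
and let $\zeta$ be a section of $\omega_YQ$. Over $X^\circ$ we can
write $\zeta=\sum_ey^{-e}b_e$, with unique sections $b_e$ of
$\omega_XQN^e$. The sum of $|\zeta|^2$ over a fibre is
$2^r\sum_e|b_e|^2/|h^e|$. Since $|\zeta|^2$ is locally integrable on
$Y(\CC)$ and $Y\to X$ is proper, the $b_e$ are locally square
integrable on $X(\CC)$. Hence they extend to global sections on $X$.
Writing $\mathbf1=(1,\dots,1)$, the trace of $h_1\cdots h_r\zeta^2$
is
$$2^r\sum_eh^{\mathbf1-e}b_e^2\ \in\ T(\omega_XQN_1\cdots N_r),$$
and this representation is nontrivial if $\zeta\ne0$. Multiplying
\eqref{eqcover} by $h_1\cdots h_r$ and taking traces gives
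\eqref{eqexact}.

Finally let $K$ be Zariski dense. Then $g\ne0$. Also $s\ne0$, since
$s=0$ would imply $t=0$ and make both representations trivial. We have
$sg\cdot f=t+csg^2$.
\end{proof}

On $X=\P^n$ the sheaf $\omega_XH^{n+1}$ is trivial for $H=\scrO(1)$.
Taking $r=0$ and $k=\lfloor n/(1-\theta)\rfloor+1$ gives the statement
following \eqref{eqintro}. With one constraint we obtain that
Hilbert's 17th problem only needs to be solved approximately:

\begin{cor}\label{h17}
Let $0\ne f\in\R[x_0,\dots,x_n]$ be a nonnegative form of degree $d$.
Suppose that there are real forms $a_i$ of degree $l-d/2$ and $b_j$ of
degree $l$, not all zero, with
$$\Bigl|\sum_jb_j^2-f\sum_ia_i^2\Bigr|\>\le\>\frac12\Bigl(\sum_j
|b_j|^2+|f|\sum_i|a_i|^2\Bigr)\quad\text{on }\CC^{n+1}.$$
Then $s_1f=s_0$ with sums of squares $s_0$ and $s_1\ne0$, where
$\deg(s_0)\le d+2l(2n+3)$.
\end{cor}

\begin{proof}
Put $h_1=-f$ and $g=\sum b_j^2+h_1\sum a_i^2$. We may assume $g\ne0$.
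Apply Theorem \ref{exact} to the zero section in place of $f$, with
$\theta=\frac12$ and $k=2n+1$. We get $t+csg^2=0$, which is a
nontrivial representation $s_0-fs_1$ of zero. So $s_0$ and $s_1$ are
not both zero, and hence $s_1\ne0$.
\end{proof}

In Theorem \ref{exact} the multiplier depends on $f$. With a slightly
larger exponent there is a uniform denominator, as in \cite{Re} and
\cite{Sch}.

\begin{thm}\label{uniform}
Assume $X(\R)\ne\emptyset$. Let $q_1,\dots,q_m$ be sections of $L$,
not all zero, and use the notation of \ref{norms} with $Y=X$ and
$E=H^{n+1}$. Let $\eta_1,\dots,\eta_D$ be an orthonormal basis of
$\scrH_{n+1}$, and put $b=\sum_i\eta_i^2$. Let $0<\theta<1$, and let
$j\ge1$ satisfy
\begin{equation}\label{eqj}
D\binom{n+2j}n\theta^j\>\le\>1-\sqrt\theta.
\end{equation}
Then $b\,g^{2j-1}f$ is a sum of squares, for every section $f$ of
$L^2$ with $|f-g|\le\theta G$. Condition \eqref{eqj} holds for some
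$j\le\frac C{1-\theta}\bigl(n\log\frac2{1-\theta}+\log D\bigr)$.
\end{thm}

\begin{proof}
Let $l=n+1+2j$. Since $X(\R)$ is Zariski dense, no nonzero positive
semidefinite Gram matrix represents zero. So the cone of sums of
squares of sections of $\omega_XEL^l$ is closed. It suffices to show
$\lambda(bg^{2j-1}f)\ge0$ for every $\lambda$ as in
Sect.~\ref{secfunc}.

Put $p=g-f$ and $\rho=\sqrt\theta$. For all real $u$ we have
$u\le\rho+(u/\rho)^{2j}$, as one sees by treating $u\le\rho$ and
$u>\rho$ separately. Nonnegative binary forms are sums of squares, so
$\rho g^{2j}+\theta^{-j}p^{2j}-pg^{2j-1}$ is a sum of squares. Hence
$$\lambda(bg^{2j-1}f)\>\ge\>(1-\rho)\,\lambda(bg^{2j})-\theta^{-j}
\lambda(bp^{2j}).$$
We have $\|p^j\eta_i\|_l\le\theta^j$, and so
$\lambda(bp^{2j})\le D\theta^{2j}\mu_l$. Lemma \ref{growth} gives
$\mu_l\le\binom{n+2j}n\mu_{n+1}$. The largest eigenvalue of a positive
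semidefinite form is at most its trace, which means
$\mu_{n+1}\le\lambda(bg^{2j})$. Together with \eqref{eqj} this proves
the claim. The last assertion follows from
$\binom{n+2j}n\le(3+6j/n)^n$.
\end{proof}

The next lemma turns bounds at real points into bounds at complex
points.

\begin{lem}\label{ds}
Let $v\in\R[x_0,\dots,x_m]$ be a form of degree $2e\ge2$ with
$|v|\le1$ on the real unit sphere, $m\ge1$. Then
$|v(z)\,w(z)^{e^2-e}|\le|z|^{2e^2}$ for all $z\in\CC^{m+1}$.
\end{lem}

\begin{proof}
By homogeneity and continuity we may assume $w(z)=1$. Then
$z=u\cosh\beta+iu'\sinh\beta$ with real orthonormal vectors $u$, $u'$,
and $|z|^2=\cosh2\beta$. The real trigonometric polynomial
$v(u\cos\phi+u'\sin\phi)$ has degree at most $2e$ and is bounded
by~$1$. By the inequality of Duffin and Schaeffer \cite{DS}, its
absolute value at $\phi=i\beta$ is at most $\cosh(2e\beta)$. Since
$x^{-2}\log\cosh x$ decreases for $x>0$, this is at most
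$(\cosh2\beta)^{e^2}$.
\end{proof}

\begin{rem}\label{reznick}
Let $f$ be a form of degree $2e$ with $\epsilon\le f\le1$ on the unit
sphere. Take for the $q_i$ the monomials of degree $e^2$, scaled so
that $g=w^{e^2}$ and $G=|z|^{2e^2}$. By Lemma \ref{ds}, the form
$fw^{e^2-e}$ satisfies \eqref{eqintro} with $\theta=1-\epsilon$. So
Theorem \ref{exact} gives a multiplier of degree $O(ne^2/\epsilon)$,
which is the order of Reznick's bound. The same argument shows that
every nonnegative form, after scaling and multiplication by a power of
$w$, satisfies \eqref{eqintro} with $\theta=1$. Thus the general case
of Hilbert's 17th problem is the excluded endpoint of Theorem
\ref{exact}.
\end{rem}

\section{Separation of conjugate points}\label{secsep}

\begin{lab}\label{setsep}
Let $q_0,\dots,q_m$ be sections of $L$ without common zero that define
a nonconstant morphism $\varphi\colon X\to\P^m$. We use \ref{norms}
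with $Y=X$ and $E=H^{n+1}$. Given an orthonormal basis $(\eta_i)$ of
$\scrH_k$, put
$$b_k=\sum_i\eta_i^2,\qquad B_k=\sum_i|\eta_i|^2.$$
These are the values of the Bergman kernel at $(z,\ol z)$ and at
$(z,z)$, respectively. By \ref{nonzero}, $B_k$ vanishes nowhere.

Fix $0<r\le\frac12$. For $z\in X(\CC)$ let $U_z$ be the connected
component containing $z$ of the set
$$\bigl\{x\in X(\CC)\colon\dist(\varphi(x),\varphi(z))<r\bigr\}.$$
Its image under complex conjugation is $U_{\ol z}$.
\end{lab}

\begin{prop}\label{sep}
There is an integer $k_0\le Cn^2r^{-2}\log(2/r)$, depending only on
$n$ and $r$, with the following property. If $k\ge k_0$ and
$U_z\cap U_{\ol z}=\emptyset$, then $|b_k(z)|\le\frac12B_k(z)$.
\end{prop}

\begin{proof}
Choose an integer $2\le j\le Cnr^{-2}\log(2/r)$ with
\begin{equation}\label{eqsmall}
64\,r^{-2}\,(2/r^2)^n\,(1-r^2/2)^j\>\le\>10^{-4},
\end{equation}
and put $k_0=100nj$. Trivialize all sheaves near $z$ in such a way
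that $G(z)=1$. Then $B_k(z)$ is the maximum of $|\eta(z)|^2$ over all
complex sections with $\|\eta\|_k=1$. If $\eta=\sum_iq_i\eta_i$, then
$|\eta(z)|^2\le\sum_i|\eta_i(z)|^2$. So Theorem \ref{skoda} implies
$B_{k+1}(z)\le\frac k{k-n}B_k(z)$, and for $k\ge k_0$ we get
\begin{equation}\label{eqratio}
\sqrt{B_k(z)/B_{k+j}(z)}\>\ge\>(1-n/k)^{j/2}\>\ge\>0.99.
\end{equation}
The maximum $B_k(z)$ is attained by
$\eta=B_k(z)^{-1/2}\sum_i\ol{\eta_i(z)}\,\eta_i$, where now $(\eta_i)$
is the basis from \ref{setsep}. We show that
$M=\int_{U_z}|\eta|^2G^{-k}$ is close to~$1$.

Put $\ell=\sum_i\ol{q_i(z)}\,q_i$ and
$u=1-|\ell|^2/G=\dist(\varphi(\cdot),\varphi(z))^2$. Let
$\chi_0\colon\R\to[0,1]$ be a smooth function with $|\chi_0'|\le8$
that equals $1$ on $[0,\frac12]$ and $0$ on $[\frac34,\infty)$. Define
$\chi=\chi_0(u/r^2)$ on $U_z$, and $\chi=0$ elsewhere. Then $\chi$ is
smooth, because $U_z$ is open and closed in $\{u<r^2\}$. A computation
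in affine coordinates centered at $\varphi(z)$ shows
$i\partial u\wedge\ol\partial u\le u\,\Omega$, where
$\Omega=i\partial\ol\partial\log G$. Hence
$i\partial\chi\wedge\ol\partial\chi\le64r^{-2}\Omega$.

Give $EL^{k+j}$ the singular metric obtained from the metric of $E$
and the weight
$$G^{-(k+j)}u^{-n}\>=\>G^{-(k+j-n)}\bigl(G-|\ell|^2\bigr)^{-n}.$$
Here $G-|\ell|^2$ is a sum of squared absolute values of complex
sections. It does not vanish identically on any component of $X(\CC)$,
since $\varphi$ is not constant. So the curvature of this metric is at
least the K\"ahler form $\Theta$ that is the sum of $\Omega$ and the
curvature of $E$. On the support of
$\alpha=\ol\partial(\chi\eta\ell^j)$ we have $u\ge r^2/2$, and hence
$|\ell|^2/G\le1-r^2/2$. By Theorem \ref{hoer}(a) and \eqref{eqsmall}
there is $v$ with $\ol\partial v=\alpha$ and
$$\int|v|^2G^{-(k+j)}\>\le\>\int|v|^2G^{-(k+j)}u^{-n}\>\le\>10^{-4}.$$
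The form $v$ is holomorphic near $z$. Since $u$ vanishes at least to
second order at $z$, the function $u^{-n}$ is not integrable there.
So $v(z)=0$. The holomorphic section $\zeta=\chi\eta\ell^j-v$
therefore satisfies $|\zeta(z)|^2=B_k(z)$ and
$\|\zeta\|_{k+j}\le\sqrt M+0.01$. Comparing with \eqref{eqratio} we
find $\sqrt M\ge0.98$, and so $1-M\le0.04$.

The conjugate section $\eta'=B_k(z)^{-1/2}\sum_i\eta_i(z)\,\eta_i$ has
mass $M$ on $U_{\ol z}$, and hence mass at most $1-M$ on $U_z$.
Splitting the integral into the parts over $U_z$ and over its
complement, we conclude
\[
\frac{|b_k(z)|}{B_k(z)}\>=\>|\bil\eta{\eta'}|\>\le\>2\sqrt{1-M}\>\le\>
0.4.\qedhere
\]
\end{proof}

Let $\rho(\varphi)$ be the infimum of the diameters of the sets
$\varphi(S)$ with respect to $\dist$, where $S$ runs through the
connected subsets of $X(\CC)$ that contain a point together with its
conjugate. If there is no such subset we put $\rho(\varphi)=1$.

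\begin{cor}\label{paths}
Assume $\rho=\rho(\varphi)>0$. There is $k\le Cn^2\rho^{-2}
\log(2/\rho)$ such that zero is a nontrivial sum of squares of
sections of $(\omega_XH^{n+1}L^k)^{2n+4}$.
\end{cor}

\begin{proof}
Take $r=\rho/3$ and $k=k_0$. If $x\in U_z\cap U_{\ol z}$, then $U_z$
contains $x$ and $\ol x$, which contradicts the definition of $\rho$.
So $|b_k|\le\frac12B_k$ everywhere. If $b_k\ne0$, apply Theorem
\ref{exact} with $f=0$, $g=b_k$, $\theta=\frac12$ and exponent $2n+1$.
This gives the nontrivial relation $t+csg^2=0$. If $b_k=0$, this
equation is itself such a relation. In both cases we multiply by the
square of a nonzero section to reach the stated sheaf.
\end{proof}

\begin{rem}
Conversely, let $\sum_iq_i^2=0$ be a nontrivial relation. After
resolving the base locus, the $q_i$ define a morphism $\varphi$ for
which $\varphi(z)$ and $\varphi(\ol z)$ are orthogonal for all $z$. So
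$\rho(\varphi)=1$. Up to blowing up, and up to the canonical class and
polynomial factors, the degree needed to certify $X(\R)=\emptyset$ is
therefore the degree needed to make $\rho$ large.
\end{rem}

\section{The Positivstellensatz}\label{secmain}

\begin{lab}\label{hyp}
Let $X\subset\P^m$ be an integral nonsingular closed subvariety of
dimension $n$. We fix an integer $a\ge0$ and a real number
$\kappa\ge1$ with the following properties:
\begin{itemize}
\item[(1)]
The sheaf $\omega_X^{-1}(a)$ has a nonzero section.
\item[(2)]
The second fundamental form of $X(\CC)\subset\P^m(\CC)$ satisfies
$|\mathrm{II}(v,v)|\le\kappa|v|^2$ at all points whose angle to
$\P^m(\R)$ is less than $1/\kappa$.
\end{itemize}
If $X$ is a complete intersection, we may take for $a$ the sum of the
degrees of the equations. In this case all sections of $\scrO_X(N)$
are restrictions of forms. Condition (2) does not keep nonreal sheets
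away from $\P^m(\R)$. For example, the quadrics
$x_m^2+t^2(x_0^2+\cdots+x_{m-1}^2)=0$ satisfy (2) with a $\kappa$ that
is independent of $t\in(0,1]$.
\end{lab}

In the following theorem, forms are evaluated at real unit vectors.

\begin{thm}\label{main}
Let $X$, $a$, $\kappa$ be as in \ref{hyp}, with $X(\R)\ne\emptyset$.
Let $e\ge1$ and $0<\epsilon\le1$, and put
$$R=\kappa+\frac{e^2}\epsilon,\qquad N_0=a+n^2R^2\log R.$$
Let $f\in\R[x_0,\dots,x_m]$ be a form of degree $2e$ with $|f|\le1$ on
$\P^m(\R)$ and $f\ge\epsilon$ on $X(\R)$.
\begin{itemize}
\item[(a)]
For some $N\le CnN_0/\epsilon$ there is a sum of squares $s\ne0$ such
that $sf$ is a sum of squares of sections of $\scrO_X(N)$.
\item[(b)]
For some $N\le C(n\log N_0+\log\deg X)N_0/\epsilon$, the sum of
squares $s$ can be chosen strictly positive on $X(\R)$ and independent
of $f$.
\end{itemize}
If instead $X(\R)=\emptyset$, then zero is a nontrivial sum of squares
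of sections of $\scrO_X(N)$ for some
$N\le Cn(a+n^2\kappa^2\log2\kappa)$.
\end{thm}

For the proof we apply \ref{setsep} to the inclusion $X\subset\P^m$,
with $L=H=\scrO_X(1)$. The curvature bound is used only in the
following lemma.

\begin{lem}\label{fixed}
Let $r\le1/(20\kappa)$. If $U_z\cap U_{\ol z}\ne\emptyset$, there is
$\xi\in X(\R)$ with $\dist(z,\xi)\le7r$.
\end{lem}

\begin{proof}
There is a point $x$ with $x,\ol x\in U_z$, and so
$\dist(x,\ol x)<2r$. Represent $x$ by a unit vector $p+ip'$ with
orthogonal real vectors $p$, $p'$ and $|p|\ge|p'|$. Then
$$\dist(x,p)\>=\>|p'|\>\le\>2|p||p'|\>=\>\dist(x,\ol x).$$
Hence $\dist(z,p)<3r$, and $U_z$ lies in a connected component $W$ of
the set $\{y\in X(\CC)\colon\dist(y,p)<4r\}$. Since $p$ is real and
$W$ contains $x$ and $\ol x$, the set $W$ is stable under conjugation.

On $W$ we have $\delta:=\delta(\cdot,p)\le8r<1/(2\kappa)$. In this
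range the Hessian of $\psi=\delta^2/2$ on $\P^m(\CC)$ is at least
$2\delta\cot2\delta\ge\frac12$. So the Hessian of $\psi|_W$ is at
least $\frac12-\kappa\delta>0$. Therefore every critical point of
$\psi|_W$ is a nondegenerate local minimum. Any trajectory of the
negative gradient flow stays in a compact subset of $W$, and converges
to one of these minima. Their basins of attraction are open and
disjoint, and they cover $W$. As $W$ is connected, there is exactly
one critical point $\xi$. It is fixed by conjugation, and
$\dist(z,\xi)<7r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $X(\R)\ne\emptyset$. Put $l=e^2$, and let $r$ be the smaller of
$1/(20\kappa)$ and $\epsilon/(168l)$. Let $k=k_0$ be as in Proposition
\ref{sep}, so that $k\le Cn^2R^2\log R$. Consider the products of an
orthonormal basis of $\scrH_k$ with the scaled monomials of degree $l$
(see \ref{reznick}). They are sections of $L'=\omega_X(n+1+k+l)$
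without common zero. Their sum of squares and its majorant are
$$g=b_k\,w^l,\qquad G=B_k\,|z|^{2l}.$$
Put $F=\frac12b_kw^{l-e}f$. We claim that
\begin{equation}\label{eqclaim}
|F-g|\>\le\>\Bigl(1-\frac\epsilon4\Bigr)G\quad\text{on }X(\CC).
\end{equation}
We have $g-F=b_kv$ with $v=w^{l-e}(w^e-\frac12f)$. By Lemma \ref{ds},
$|v|\le\frac32$ on the complex unit sphere. Represent $z\in X(\CC)$ by
a unit vector. If $U_z\cap U_{\ol z}=\emptyset$, Proposition \ref{sep}
gives $|b_kv|\le\frac34B_k$ at $z$. Otherwise, by Lemma \ref{fixed},
there is $\xi\in X(\R)$ with $\delta(z,\xi)\le14r$, and we have
$|v(\xi)|\le1-\epsilon/2$. After a change of phase, $z$ is joined to
$\xi$ by an arc of a great circle of length at most $14r$. On this
circle $v$ is a trigonometric polynomial of degree at most $2l$, so
Bernstein's inequality bounds its derivative by $3l$. Thus
$$|v(z)|\>\le\>1-\frac\epsilon2+42lr\>\le\>1-\frac\epsilon4.$$
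Since $|b_k|\le B_k$, this proves \eqref{eqclaim}.

(a)
Apply Theorem \ref{exact} without constraints and with the exponent
$k'=\lfloor4n/\epsilon\rfloor+1$. We find that $f$, multiplied by a
nonzero sum of squares, is a sum of squares of sections of
$\omega_X(n+1)\,L'^{\,k'+2}$. Let $\tau\ne0$ be a section of
$\omega_X^{-1}(a)$. Multiplication by $\tau^{2(k'+3)}$ gives the
assertion, with $N\le(k'+3)(a+n+1+k+l)$.

(b)
Apply Theorem \ref{uniform} to \eqref{eqclaim}. The resulting
multiplier does not depend on $f$. It is strictly positive on $X(\R)$,
since all linear systems involved are free of base points by
\ref{nonzero}. Multiplication by a power of $\tau$ shows
$D\le h^0(\scrO_X(N_1))$ for some $N_1\le CnN_0$. Induction over
general hyperplane sections gives
$h^0(\scrO_X(N_1))\le\deg(X)\binom{N_1+n}n$. Hence \eqref{eqj} holds
for some $j\le C(n\log N_0+\log\deg X)/\epsilon$.

To pass to powers of $\scrO_X(1)$ we need a positive replacement for
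$\tau^2$. We obtain it by letting the multiplier keep its own sheaf
where necessary: the identity just found consists of sections of
$\omega_X^u(u')$, with $u\le C(n+j)$ and $u'\le C(n+j)N_0$. If
$\omega_X^{-1}(a)$ has no real base points, as for a complete
intersection, we multiply by the $u$-th power of the sum of the
squares of a basis of its sections. In general, multiplication by
$\tau^u$ identifies $\omega_X^u(u')$ with a subsheaf of $\scrO_X(N)$,
$N=ua+u'$. Strict positivity in (b) is then to be understood for $s$
as a section of the square of the corresponding subsheaf
$\omega_X^u(u'-e)$.

Finally let $X(\R)=\emptyset$, and take $r=1/(20\kappa)$. By Lemma
\ref{fixed} and Proposition \ref{sep} we have $|b_k|\le\frac12B_k$
everywhere. Now argue as in Corollary \ref{paths}, and multiply by an
even power of $\tau$.
\end{proof}

\section{Systems of equations and a lower bound}\label{secsys}

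For subschemes of $\P^n$ one can dispense with all regularity
assumptions, and also with denominators. The ideal in the next theorem
need not be radical, and its zero set may have components of any
dimension.

\begin{thm}\label{systems}
Let $I\subset\R[x_0,\dots,x_n]$ be generated by forms of degree at
most $d$. Let $0\le\theta<1$, and assume $|w(z)|\le\theta|z|^2$ for
every complex zero $z$ of $I$. Then $-w^N$ is congruent modulo $I$ to
a sum of squares of forms of degree $N$, where
$$N\>=\>(n+2)d+2+\Bigl\lfloor\frac{n\theta}{1-\theta}\Bigr\rfloor.$$
\end{thm}

\begin{proof}
We may assume that $I$ is generated by forms $f_1,\dots,f_s$ of degree
exactly~$d$. Suppose that the assertion fails. Then the convex cone
spanned by $I_{2N}$ and the squares is not the whole space of forms of
degree $2N$. So there is a linear functional $\lambda\ne0$ that
vanishes on $I_{2N}$ and is nonnegative on squares. Necessarily
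$\lambda(w^N)>0$.

Put $k=\lfloor n/(1-\theta)\rfloor+1$. We use \ref{norms} with
$Y=\P^n$, $q_i=x_i$ and $E=\scrO((n+2)d)$. For $0<t\le1$ we give $E$
the metric with weight
$$W_t\>=\>\Bigl(\sum_i|f_i|^2+t|z|^{2d}\Bigr)^{-(n+2)}.$$
The space $\scrH_k$ consists of all forms of degree $N-2$. Denote its
inner product by $\bil\cdot\cdot_t$, and let $\eta_t$ be an extremal
form as in Proposition \ref{extremal}. Since $\lambda(w^N)>0$ we have
$\mu_k>0$. Taking $p=w$ in that proposition we get
$\|w\eta_t\|_{k+2}\ge1-n/k$. In other words, the probability measure
$\nu_t=|\eta_t|^2W_t|z|^{-2k}$ satisfies
$$\int\frac{|w|^2}{|z|^4}\,d\nu_t\>\ge\>\Bigl(1-\frac nk\Bigr)^2.$$
Choose $\theta'$ with $\theta<\theta'<1-n/k$. The compact set
$S=\{|w|\ge\theta'|z|^2\}$ in $\P^n(\CC)$ contains no zero of $I$, and
$\nu_t(S)\ge(1-n/k)^2-\theta'^2>0$ for all $t$.

The weights $W_t$ increase as $t$ decreases, so the forms $\eta_t$ are
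bounded. Along a suitable sequence $t\to0$ they converge to a form
$\eta_0$. The weights are uniformly bounded on $S$, and therefore
$\eta_0\ne0$. By Fatou's lemma, $\eta_0$ has finite norm for the
weight $W_0$. Theorem \ref{skoda}, applied to $f_1,\dots,f_s$ with the
exponent $n+1$ and with $E=\scrO(k)$, shows $\eta_0\in I$.

Being extremal, $\eta_t$ is an eigenvector: we have
$\lambda(\eta_t\zeta w^2)=\mu_k\bil{\eta_t}\zeta_t$ for all
$\zeta\in\scrH_k$. It follows that $\bil{\eta_t}{\eta_0}_t=0$ for all
$t$. But $\eta_t\sqrt{W_t}$ is bounded in $L^2$ and converges almost
everywhere to $\eta_0\sqrt{W_0}$, so it converges weakly. By dominated
convergence, $\eta_0\sqrt{W_t}$ converges strongly to the same limit.
Hence $\bil{\eta_t}{\eta_0}_t\to\bil{\eta_0}{\eta_0}_0>0$, which is a
contradiction.
\end{proof}

\begin{cor}\label{round}
Let $I$ be generated by forms of degree at most $d$, and let
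$N>(n+2)d+2$. Suppose that some nonzero linear functional on the forms
of degree $2N$ vanishes on $I_{2N}$ and is nonnegative on squares.
Then $I$ has a complex zero $z$ with
$$\dist\bigl(z,\P^n(\R)\bigr)^2\>\le\>\frac n{2\,(N-(n+2)d-2)}.$$
\end{cor}

\begin{proof}
The functional is positive on $w^N$. So no identity as in Theorem
\ref{systems} exists with an exponent $\le N$. The case $\theta=0$
shows that $I$ has a complex zero. Let $\theta$ be the maximum of
$|w(z)|/|z|^2$ over all zeros. Then either $\theta=1$ or
$N-(n+2)d-2<n/(1-\theta)$. For a unit vector $z=p+ip'$ as in the proof
of Lemma \ref{fixed} we have $1-|w(z)|=2|p'|^2=2\dist(z,p)^2$.
\end{proof}

We conclude by showing that the factor $n$ in these results cannot be
avoided. We use the following theorem of Grigoriev \cite{Gr}, see also
\cite{La}. For odd $n$ there is a linear functional $\Lambda$ on the
polynomials of degree at most $n-1$ in $x_1,\dots,x_n$, with
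$\Lambda(1)=1$, that is nonnegative on squares and vanishes on all
multiples of the $x_i^2-1$ and of $x_1+\cdots+x_n$.

\begin{prop}\label{lower}
Let $n\ge5$ be odd and $0<\theta<1$. There is a quartic form $f$ in
$n+1$ variables that satisfies \eqref{eqintro}, and for which every
identity $sf=t$ with sums of squares of forms $s\ne0$ and $t$ has
$\deg(t)\ge n+1$.
\end{prop}

For $\theta=\frac12$, Theorem \ref{exact} gives such an identity with
$\deg(t)\le8n+12$.

\begin{proof}
Let $q_0=x_0(x_1+\cdots+x_n)$ and $q_i=x_i^2-x_0^2$ for $i=1,\dots,n$.
Since $n$ is odd, these forms have no common zero in $\P^n(\CC)$. So
$f=\sum_iq_i^2-\epsilon x_0^4$ satisfies \eqref{eqintro} for small
$\epsilon>0$. Assume $sf=t$ with $\deg(t)\le n-1$, and set $x_0=1$.

Let $u\in\R^n$. Modulo $x_i^2-1$, the polynomial $q_i(x+u)$ is
congruent to $2u_ix_i+u_i^2$, and
$$8u_i^2+2u_i^4-(2u_ix_i+u_i^2)^2\>\equiv\>(2u_ix_i-u_i^2)^2.$$
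Modulo $q_0$ we have $q_0(x+u)\equiv\sum_iu_i$. Therefore
$$0\>\le\>\Lambda\bigl(t(x+u)\bigr)\>\le\>\Bigl(\sum_i(8u_i^2+2u_i^4)+
\bigl(\textstyle\sum_iu_i\bigr)^2-\epsilon\Bigr)\,
\Lambda\bigl(s(x+u)\bigr).$$
As $\Lambda(s(x+u))\ge0$, this expression vanishes for all small $u$.
But it is a polynomial in $u$ with the same leading form as $s$, which
is a contradiction.
\end{proof}

The same functional shows that the ideal $(q_0,\dots,q_n)$ requires
$N\ge(n+1)/2$ in Theorem \ref{systems}, where our bound is $N=2n+6$.

\end{document}
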